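\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{Corollary*}{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}

\title[Counting subpolygons in frieze patterns]{Counting subpolygons in frieze patterns and\\ Manin's conjecture for point configurations}
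\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Frieze pattern, subpolygon, Grassmannian, rational point, Manin's conjecture}
\subjclass[2020]{05E99, 11D45, 13F60, 14G05}

\begin{document}

\begin{abstract}
Conway-Coxeter friezes are counted by the Catalan numbers. We give two asymptotic counts of the friezes with coefficients that occur as their subpolygons. When they are ordered by their edge labels, the answer is an explicit Euler product times the volume of a space of tropical friezes. When they are taken up to rescaling and ordered by height, the problem is an instance of Manin's conjecture, and we solve it in every rank. We prove the Manin-Peyre conjecture over $\QQ$ for the moduli space of $n$ ordered points in $\PP^{k-1}$, for all $n\ge5$ and $2\le k\le n-2$. The first two members of this family are the quintic del Pezzo surface and the Segre cubic, where the conjecture is a theorem of de la Bret\`eche.
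\end{abstract}

\maketitle

\section{Introduction}

A frieze pattern in the sense of Coxeter \cite{Cox71} is a band of numbers whose adjacent $2\times2$-determinants equal $1$. Conway and Coxeter \cite{CC73} matched the patterns of positive integers with triangulated polygons, and so counted them by Catalan numbers. Cluster algebras have since produced many variants, and for each of them one asks which friezes exist and how many there are. For the Dynkin types, the count was begun in \cite{CC73} and \cite{FP16} and completed in \cite{Zha}.

Allowing arbitrary labels on the edges of the polygon leads to friezes with coefficients, proposed by Propp \cite{Propp} and developed by Cuntz, Holm and J{\o}rgensen \cite{CHJ}. For given edge labels there are finitely many of them \cite{CHJ}. Cuntz and Holm \cite{CH} decided which ones are subpolygons of Conway-Coxeter friezes, and Cuntz \cite{Cun} treated the same question for $\SL_k$-friezes. This paper is about the other question: how many are there?

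A square with edge labels $a,b,c,d$ carries one frieze for each divisor of $ac+bd$, so a regular answer can only be expected on average. Let $F_n(B)$ be the number of friezes with coefficients on an $n$-gon whose edge labels are at most $B$. Let $S_n(B)$ be the number of those that are subpolygons of Conway-Coxeter friezes.

\begin{TheoremA}
Let $n\ge4$. As $B\to\infty$,
\begin{align*}
F_n(B)&\sim \frac{\zeta(2)}{\zeta(n-1)}\,V_n\,B^n(\log B)^{n-3},\\
S_n(B)&\sim \frac{\zeta(n)}{\zeta(2)^{n-1}}\prod_{\ell\text{ prime}}\Big(1-\frac1{(\ell+1)^{n-1}}-\frac{s_\ell}{\ell^{n}}\Big)\,V_n\,B^n(\log B)^{n-3}.
\end{align*}
Here $V_n>0$ is the volume of the space of nonnegative tropical friezes with edge labels $1$, and $s_\ell$ is the probability that $n$ independent uniform points cover $\PP^1(\FF_\ell)$.
\end{TheoremA}

Our main result concerns friezes up to rescaling at the vertices, and it holds in every rank $k$. Such a class is a configuration of $n$ points in $\PP^{k-1}(\QQ)$. Take any configuration in general position, that is, with any $k$ points spanning. Represent its points by integer vectors, with $k\times k$-minors $p_I$. Consider the products $p_{I_1}\cdots p_{I_n}$ in which every index occurs exactly $k$ times. The \emph{height} $H$ of the configuration is the largest absolute value of these products divided by their greatest common divisor. It is an anticanonical height on a smooth projective variety $X_{k,n}$ of dimension $(k-1)(n-k-1)$ and Picard rank $n$. This variety is Fano if $\gcd(k,n)=1$ and weak Fano in general.

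\begin{TheoremB}
Let $n\ge5$ and $2\le k\le n-2$. The number of $\PGL_k(\QQ)$-orbits of configurations of $n$ ordered points of $\PP^{k-1}(\QQ)$ in general position with $H\le B$ is asymptotic to
\[
\gamma_{k,n}\,B(\log B)^{n-1},
\]
where $\gamma_{k,n}>0$ is Peyre's constant. These points are equidistributed for the Tamagawa measure. Thus the Manin-Peyre conjecture holds for $X_{k,n}$ over $\QQ$.
\end{TheoremB}

\begin{Corollary*}
For these $k$ and $n$, the number of rescaling classes of $n$-gons in $\SL_k$-friezes with $H\le B$ is asymptotic to $\gamma^+_{k,n}B(\log B)^{n-1}$ with $\gamma^+_{k,n}>0$. For Conway-Coxeter friezes, $\gamma^+_{2,n}=2\gamma_{2,n}/(n-1)!$.
\end{Corollary*}

The conjecture is due to Manin and his collaborators \cite{FMT}, and the constant to Peyre \cite{Pey95,Pey03}. The variety $X_{2,5}$ is the split quintic del Pezzo surface, and $X_{2,6}$ is a small resolution of the Segre cubic. In these two cases de la Bret\`eche \cite{Bre02,Bre07} proved the asymptotic formula; see also \cite{Bro}. To our knowledge Theorem~B is new in all cases other than these and their Gale duals $X_{3,5}$ and $X_{4,6}$. Unlike the papers just cited, we obtain no explicit error term.

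Both proofs imitate the Conway-Coxeter induction: a configuration is built one vertex at a time. The point is to choose the order so that each new vector ranges over a region that is large in every direction of the lattice. Several ingredients are borrowed. We use the universal torsor method \cite{Sal}, and the torsor is the cone over a Grassmannian, as Skorobogatov \cite{Sko} showed for $X_{2,5}$. Counting subspaces inductively, uniformly in the shape of the lattice, goes back to Schmidt \cite{Sch} and Thunder \cite{Thu}. Large primes are handled by Ekedahl's sieve \cite{Eke}. The space with volume $V_n$ is a tropical analogue of the superunitary region of Gunawan and Muller \cite{GM}.

Section~\ref{sec:def} recalls friezes with coefficients. Section~\ref{sec:results} defines the constants and states the precise results, which are proved in Section~\ref{sec:proof}. Section~\ref{sec:example} works out squares, pentagons and heptagons.

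\section{Friezes with coefficients}\label{sec:def}

The vertices of an $n$-gon are numbered by $[n]=\{1,\dots,n\}$, and we do not identify friezes that differ by a rotation. The letter $\ell$ denotes a prime. Implied constants may depend on $k$, $n$ and on fixed test functions.

\begin{Definition}
A \emph{frieze with coefficients} on an $n$-gon assigns a positive integer $c_{ij}=c_{ji}$ to every edge and diagonal so that
\[
c_{ir}c_{js}=c_{ij}c_{rs}+c_{is}c_{jr}\qquad(i<j<r<s).
\]
It is a \emph{Conway-Coxeter frieze} if all edges have label $1$. Restriction to a subset of the vertices gives a \emph{subpolygon}.
\end{Definition}

These Ptolemy relations are the Pl\"ucker relations in rank two. In general, let $G$ be the affine cone over the Grassmannian $\mathrm{Gr}(k,n)$, as a scheme over $\ZZ$. Its coordinates $p_I$ are indexed by the $k$-subsets $I\subset[n]$. A $k\times n$-matrix $v=(v_1,\dots,v_n)$ gives the point $p(v)$ formed by its maximal minors. The matrices of rank $k$ form a Zariski locally trivial $\SL_k$-torsor over $G\setminus\{0\}$. In particular, points of $G(\ZZ)$ with coprime coordinates correspond bijectively to $\SL_k(\ZZ)$-orbits of matrices whose columns span $\ZZ^k$.

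\begin{Definition}
A \emph{frieze with coefficients of rank $k$} is a point of $G(\ZZ)$ with all $p_I>0$. It is an \emph{$\SL_k$-frieze} if $p_I=1$ for all cyclic intervals $I$. A \emph{rescaling} multiplies each $p_I$ by $\prod_{i\in I}t_i$, for positive reals $t_1,\dots,t_n$.
\end{Definition}

\begin{Theorem}[{\cite[Theorem 3.2]{CH}}]\label{thm:CH}
A frieze with coefficients is a subpolygon of a Conway-Coxeter frieze exactly when
\begin{enumerate}
\item the three labels of each triangle have equal pairwise greatest common divisors, and
\item for no prime $\ell$ do all labels of some $(\ell+1)$-subpolygon have the same positive $\ell$-adic valuation.
\end{enumerate}
\end{Theorem}

We use this criterion in the following form, which is due to Cuntz \cite{Cun}.

\begin{Lemma}\label{lem:CH}
Write a frieze with coefficients as $c_{ij}=d\cdot\det(v_i,v_j)$ for $i<j$, where $v_1,\dots,v_n$ span $\ZZ^2$ and $d\ge1$. It is a subpolygon of a Conway-Coxeter frieze if and only if all $v_i$ are primitive and, for each $\ell\mid d$, they do not cover $\PP^1(\FF_\ell)$.
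\end{Lemma}

\begin{proof}
If $v_i\equiv0\pmod\ell$, choose $j,r$ with $\ell\nmid\det(v_j,v_r)$. Then the triangle $i,j,r$ violates (1). If $v_i$ is primitive, moving it to $(1,0)$ shows that common divisors of $\det(v_i,v_j)$ and $\det(v_i,v_r)$ divide $\det(v_j,v_r)$. So (1) says that all $v_i$ are primitive.

Assume (1). If all labels of an $(\ell+1)$-subpolygon have valuation $m$, then $\ell^m\mid d$ by \cite[Proposition 4.2]{CH}, so $m$ is the valuation of $d$. Hence (2) fails at $\ell$ exactly when $\ell\mid d$ and $\ell+1$ of the vectors are pairwise independent modulo $\ell$.
\end{proof}

In any rank, an integer matrix with primitive columns and positive maximal minors can be enlarged, by inserting columns, to one that defines an $\SL_k$-frieze \cite{Cun}. We need this only for the Corollary.

Finally, dividing the standard volume form on matrices by that of $\SL_k$ gives a nowhere vanishing volume form $\omega$ on $G\setminus\{0\}$. Put $\Delta=p_{[k]}$ and $y_{ij}=p_{[k]\setminus\{i\}\cup\{j\}}$ for $i\le k<j$. These are coordinates where $\Delta\ne0$, and there
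\begin{equation}\label{eq:omega}
\omega=\pm\,\Delta^{k-1}\,\Delta^{(1-k)(n-k)}\,d\Delta\prod dy_{ij}.
\end{equation}
Indeed, the first $k$ columns contribute $\Delta^{k-1}d\Delta$, and column $j>k$ contributes $\Delta^{1-k}\prod_idy_{ij}$.

\section{Counting $n$-gons in frieze patterns}\label{sec:results}

A \emph{tropical frieze} is a family of real numbers $x_{ij}=x_{ji}$ with
\[
x_{ir}+x_{js}=\max(x_{ij}+x_{rs},\,x_{is}+x_{jr})\qquad(i<j<r<s).
\]
Its values on the edges and on the diagonals of a triangulation can be chosen freely and determine it. A flip changes these coordinates by a volume preserving piecewise linear map.

\begin{Definition}
Let $\Omega_n$ be the set of tropical friezes with value $1$ on all edges and nonnegative values on all diagonals. Let $V_n$ be its volume in the coordinates of any triangulation.
\end{Definition}

The constant frieze $1$ is an interior point of $\Omega_n$, so $V_n>0$. We shall see that $\Omega_n$ is bounded. This explains the notation of Theorem~A.

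For Theorem~B, let $n\ge5$ and $2\le k\le n-2$. Put
\[
M=\Big\{m\in\ZZ^n: k\mid\textstyle\sum m_i\Big\},\qquad e_I=\sum_{i\in I}e_i,\qquad\kappa=(k,\dots,k).
\]
The split torus $T$ with character group $M$ acts on $G$, with $p_I$ of weight $e_I$. The form $\omega$ has weight $\kappa$. Choose $\theta\in\QQ^n$ with coordinate sum $k$ such that $\theta(S)=\sum_{i\in S}\theta_i$ is not an integer for $\emptyset\ne S\subsetneq[n]$. We take $\theta$ so close to $\kappa/n$ that, for all $S$ and all integers $j$,
\begin{equation}\label{eq:theta}
\theta(S)\le j\ \Rightarrow\ k|S|\le jn,\qquad\theta(S)>j\ \Rightarrow\ k|S|\ge jn.
\end{equation}
If $\gcd(k,n)=1$ we take $\theta=\kappa/n$. A matrix over a field is \emph{stable} if $\theta(S)\le\rk(v_i:i\in S)$ for all $S\subseteq[n]$. Stable matrices define an open subscheme $U\subset G$.

\begin{Proposition}\label{prop:X}
\begin{enumerate}
\item[(a)] The unstable matrices form a closed subscheme of codimension at least $2$ over every field.
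\item[(b)] The quotient $X=X_{k,n}=U/T$ is smooth and projective over $\ZZ$, and $\pi:U\to X$ is a Zariski locally trivial $T$-torsor.
\item[(c)] The Picard group of $X_{\overline\QQ}$ is $M$, the effective cone is spanned by the $e_I$, and the anticanonical class is $\kappa$.
\item[(d)] The monomials in the $p_I$ of weight $\kappa$ have no common zero on $U$.
\end{enumerate}
\end{Proposition}

Let $U^\circ\subset U$ be given by $\prod_Ip_I\ne0$, and let $X^\circ$ be its image. Then $X^\circ(\QQ)$ is the set of orbits counted in Theorem~B. By (b), every point of $X(\QQ)=X(\ZZ)$ has exactly $|T(\ZZ)|=2^n$ lifts to $U(\ZZ)$. By (d), its height is $H_\infty(p)$ for any such lift $p$, where $H_\infty$ is the largest absolute value of a monomial of weight $\kappa$.

Peyre's constant is $\gamma_{k,n}=\alpha\cdot\tau(X(\mathbb A_\QQ))$; there is no further factor because the Galois action on the Picard group is trivial. The two factors are as follows \cite{Pey95,Pey03,Sal}. For $x\in\RR^n$ put $x_I=\sum_{i\in I}x_i$ and $h(x)=k\sum x_i$. The dual of the effective cone is $\mathcal C=\{x:x_I\ge0\text{ for all }I\}$. The lattice dual to $M$ has covolume $1/k$, so
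\begin{equation}\label{eq:alpha}
\alpha=\frac{k}{(n-1)!}\int_{\mathcal C}e^{-h(x)}dx=\frac1{k!\,(n-k)!\,k^{n-k-1}(n-k)^{k-1}}.
\end{equation}
To evaluate the integral, assume $x_1\le\dots\le x_n$, which loses a factor $n!$. The coordinates $r_0=x_{[k]}$ and $r_i=x_{i+1}-x_i$ then range over the positive orthant, with Jacobian $k$, and
\[
h=nr_0+\sum_{1\le i<k}i(n-k)r_i+\sum_{i\ge k}k(n-i)r_i.
\]

The Tamagawa measure is $\tau=\tau_\infty\times\tau_{\rm fin}$ with $\tau_{\rm fin}=\prod\tau_\ell$. The measure $\tau_\ell$ gives mass $(1-1/\ell)^n\ell^{-m\dim X}$ to each residue class of $X(\ZZ_\ell)$ modulo $\ell^m$. On $U(\RR)$, the invariant measure $|\omega|/H_\infty$ is locally the product of $\tau_\infty$ and the Haar measure of $T(\RR)$. The latter is $k\,dx$ on each of the $2^n$ components, where $x\in\RR^n$ acts by $(x\cdot p)_I=e^{x_I}p_I$.

\begin{Theorem}\label{thm:manin}
For every continuous function $g$ on $X(\mathbb A_\QQ)=X(\RR)\times\prod X(\ZZ_\ell)$,
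\[
\lim_{B\to\infty}\frac1{B(\log B)^{n-1}}\sum_{P\in X^\circ(\QQ),\ H(P)\le B}g(P)=\alpha\int g\,d\tau.
\]
\end{Theorem}

This is the precise form of Theorem~B. As usual, equidistribution implies the conjecture for every other adelic metric on the anticanonical bundle \cite[Section 3]{Pey95}.

\section{Proof of the main results}\label{sec:proof}

\subsection{Lattice points}

We use two standard facts about lattices in $\RR^m$.
\begin{enumerate}
\item[(L1)] A symmetric convex body containing $m$ independent points of $\ZZ^m$ contains $O(\vol)$ points of $\ZZ^m$.
\item[(L2)] If a lattice contains $m$ independent vectors of length $o(1)$, then the sum of $\varphi$ over any coset is $(\int\varphi+o(1))/\text{covolume}$. This is uniform for $\varphi$ in an equicontinuous family with uniformly bounded supports.
\end{enumerate}

A \emph{weight} is a function $f$ on integer matrices with $k$ rows that depends only on the matrix modulo some $q$ and is invariant under $\GL_k(\ZZ/q)$ acting on the left. Its mean over all residues is $\EE(f)$. Averaging a weight over some of the columns gives a weight with the same mean. Put $Z_k=\zeta(2)\cdots\zeta(k)$.

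\begin{Lemma}\label{lem:base}
Let $A$ run through the $\SL_k(\ZZ)$-orbits of nonsingular integer $k\times k$-matrices. For all $Y>0$ there are $O(Y^k)$ orbits with $|\det A|\le Y$. For a weight $f$ and $\varphi\in C_c(\RR\setminus\{0\})$, as $Y\to\infty$,
\[
\sum_Af(A)\,\varphi(\det A/Y)=\Big(Z_k\,\EE(f)\int\varphi(z)|z|^{k-1}dz+o(1)\Big)Y^k.
\]
\end{Lemma}

\begin{proof}
The two signs of $\det A$ contribute alike. By linearity and the Chinese Remainder Theorem, we may assume $f=\prod_{\ell\mid q}f_\ell$ with $f_\ell\ge0$. The series $\sum_{\det A>0}f(A)(\det A)^{-s}$ is an Euler product with factors
\[
\frac1{\vol\GL_k(\ZZ_\ell)}\int_{\mathrm{Mat}_k(\ZZ_\ell)}f_\ell(A)\,|\det A|_\ell^{s-k}\,dA.
\]
For $f=1$ it is $\zeta(s)\zeta(s-1)\cdots\zeta(s-k+1)$. In general it is this product times a function that is holomorphic for $\operatorname{Re}s>k-1$ and equals $\EE(f)$ at $s=k$. Now apply the Wiener-Ikehara theorem.
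\end{proof}

We need Ekedahl's sieve \cite{Eke} for regions that are not boxes. The usual proof applies.

\begin{Lemma}\label{lem:sieve}
Let $Z\subset\mathbb A^m_\ZZ$ be closed, with $Z_\QQ$ of codimension at least $2$. Let $E\subset\ZZ^m$ be a set in which $z_i$ is confined to an interval of length $R_i\ge R\ge2$ once $z_1,\dots,z_{i-1}$ are given, and in which all $|z_i|\le R^C$. If $Q$ is large in terms of $Z$, then the number of $z\in E$ that reduce into $Z(\FF_\ell)$ for some $\ell>Q$ is
\[
O_{Z,C}\big((Q^{-1}+R^{-1})R_1\cdots R_m\big).
\]
\end{Lemma}

\begin{proof}
For $\ell\le R$, a residue class contains at most $\prod(2R_i/\ell)$ points of $E$, and $|Z(\FF_\ell)|\ll\ell^{m-2}$. So the primes $Q<\ell\le R$ give the first term.

For $\ell>\max(Q,R)$ we use induction on $m$. If $m\le1$, then $Z(\FF_\ell)$ is empty. Otherwise write $z=(z',z_m)$. View the equations of $Z$ as polynomials in $z_m$, and let $Z'\subset\mathbb A^{m-1}$ be defined by their coefficients. Since $Z'\times\mathbb A^1\subset Z$, the induction hypothesis covers the points for which $z'$ reduces into $Z'$.

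By dimension, the ideal of $Z$ contains a nonzero polynomial $\Phi(z')$. There are $O(R^{-1}\prod R_i)$ points with $\Phi(z')=0$, as one sees by fixing one coordinate at a time. For any other $z'$, the prime $\ell$ is one of the $O(1)$ prime divisors of $\Phi(z')$ exceeding $R$. If $z'$ does not reduce into $Z'$, then $z_m$ is a root modulo $\ell$ of a nonzero polynomial of bounded degree. This leaves $O(R_m/R)$ values of $z_m$.
\end{proof}

\subsection{Bounded edge labels}

In this subsection $k=2$. A \emph{realization} of an $m$-gon is an $\SL_2(\ZZ)$-orbit of integer vectors $v_1,\dots,v_m$ with $c_{ij}=\det(v_i,v_j)>0$ for $i<j$. A $2$-gon has two edges with the same label.

Given an ordering $\sigma$ of the vertices, start with the segment joining the first two and insert the others one by one. Let $v$ be the vector being inserted, and let $u,w$ be its neighbours in the polygon built so far. If the new vertex has a smaller or larger number than all earlier ones, we change the sign of one neighbour. Then
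\[
e=\det(u,w),\qquad a=\det(u,v),\qquad c=\det(v,w)
\]
label one old edge and two new edges, and $ev=cu+aw$. Conversely, every $v\in\ZZ^2$ with $a,c>0$ extends the realization. The segments that occur are the edges and diagonals of a triangulation $\cT_\sigma$. We also use $e,a,c$ as names for the three segments.

We call $\sigma$ \emph{good} for a frieze with positive real labels if $e\le a+c$ at every step and $e\le\min(a,c)$ at the first step. Then no label on $\cT_\sigma$ exceeds the sum of the edge labels.

\begin{Lemma}\label{lem:upperA}
\begin{enumerate}
\item[(a)] Every frieze with positive real labels has a good ordering.
\item[(b)] There are $O(\prod_{s\text{ edge}}C_s)$ realizations for which $\sigma$ is good and $C_s\le c_s<2C_s$ for all $s\in\cT_\sigma$.
\item[(c)] Let $m\ge3$, $B\ge2$ and $B_1,\dots,B_m\le B$. There are $O(B_1\cdots B_m(\log B)^{m-3})$ realizations whose $i$-th edge label is at most $B_i$ for all $i$.
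\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Represent the frieze by real vectors, and let $v$ be a longest one. Then $ev=cu+aw$ gives $e\le a+c$. Delete $v$ and repeat. When a triangle is left, start with its side of smallest label.

(b) The starting segment $s$ has $O(C_s^2)$ realizations by Lemma~\ref{lem:base}. At a later step, $v$ lies in the parallelogram
\[
|\det(u,z)|\le4C_a,\qquad|\det(z,w)|\le4C_c.
\]
Since $e\le4\max(C_a,C_c)$, this parallelogram contains $u$ or $w$. If there is any admissible $v$, then (L1) applies and gives $O(C_aC_c/C_e)$ choices. The product of these bounds telescopes.

(c) Sum (b) over $\sigma$ and over powers of two $C_s\ge1$. The sums for the edges are geometric, and each diagonal has $O(\log B)$ ranges.
\end{proof}

\begin{Proposition}\label{prop:edges}
For $n\ge4$ and a weight $f$, the sum of $f$ over all realizations of an $n$-gon with edge labels at most $B$ is
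\[
\big(\zeta(2)\EE(f)V_n+o(1)\big)B^n(\log B)^{n-3}.
\]
\end{Proposition}

\begin{proof}
\emph{Step 1: one box.} Fix $\delta>0$ and an ordering $\sigma$ of an $m$-gon. Let $C_s\in[B^\delta,B]$ for $s\in\cT_\sigma$, with $C_e\le B^{-\delta}\max(C_a,C_c)$ at every step. We claim that, for $\varphi\in C_c((0,\infty)^{\cT_\sigma})$ and uniformly in the $C_s$,
\begin{equation}\label{eq:box}
\sum_vf(v)\,\varphi\big((c_s/C_s)_s\big)=\Big(\zeta(2)\EE(f)\int\varphi\,d\omega_m+o(1)\Big)\prod_{s\text{ edge}}C_s.
\end{equation}
Here $d\omega_2=z\,dz$, and $d\omega_m=\prod_{\text{edges}}dz_s\prod_{\text{diagonals}}dz_s/z_s$ for $m\ge3$.

For $m=2$ this is Lemma~\ref{lem:base}. For the induction step, note that dividing a vector by an integer $r$ divides two edge labels by $r$. By Lemma~\ref{lem:upperA}(c), or Lemma~\ref{lem:base} for $2$-gons, the realizations in which some vector is divisible by some $r>B^{\delta/2}$ are therefore negligible. This holds both for the $m$-gon and for the $(m-1)$-gon.

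Now fix a remaining realization of the $(m-1)$-gon, and assume by symmetry that $C_c\ge C_a$. The map $v\mapsto(a/C_a,c/C_c)$ sends $\ZZ^2$ to a lattice of covolume $e/(C_aC_c)$. This lattice contains $(0,e/C_c)$, the image of $u$. It also contains a vector with first coordinate $r/C_a$, where $r\le B^{\delta/2}$ is the greatest common divisor of the entries of $u$. So it contains two independent vectors of length $O(B^{-\delta/2})$.

Apply (L2) to each residue class of $v$ modulo $q$. The sum over $v$ replaces $f$ by its average over $v$, replaces $\varphi$ by $z_e^{-1}\int\varphi\,dz_a\,dz_c$, and contributes the factor $C_aC_c/C_e$. This proves \eqref{eq:box}.

\emph{Step 2: the limit measure.} We may assume $f\ge0$. For each realization with edge labels at most $B$, place the mass $f(v)B^{-n}(\log B)^{3-n}$ at the point $x(v)=(\log c_{ij}/\log B)$. By Lemma~\ref{lem:upperA}(c) the total mass is bounded. The points stay in a compact set, because all labels arise by Ptolemy relations from labels in $[1,nB]$ on a triangulation. Let $\mu$ be a weak limit along a sequence $B\to\infty$. It suffices to show that $\mu$ is $\zeta(2)\EE(f)$ times the volume on $\Omega_n$.

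Realizations with an edge label below $\varepsilon B$ have mass $O(\varepsilon)$. For all others, $x(v)$ is within $O_\varepsilon(1/\log B)$ of the tropical frieze with edge values $1$ and the same values on the diagonals of any given triangulation. So $\mu$ is supported on $\Omega_n$. By Lemma~\ref{lem:upperA}(b), the realizations for which $\sigma$ is good and whose diagonal coordinates on $\cT_\sigma$ lie in a cube of side $\eta$ have mass $O((\eta+1/\log B)^{n-3})$. Hence $\mu$ is absolutely continuous.

Let $x\in\Omega_n$. Consider the real friezes with labels $B^{x_s}$ on a fixed triangulation. Some ordering $\sigma$ is good for them for arbitrarily large $B$. Taking logarithms gives $x_e\le\max(x_a,x_c)$ at every step and $x_e\le\min(x_a,x_c)$ at the first. Going backwards through the steps gives $x_s\le1$ on $\cT_\sigma$. In particular, $\Omega_n$ is bounded.

Outside a null set, the values of $x$ on the diagonals of any triangulation are pairwise distinct and differ from $0$ and $1$. Take such an $x$. The diagonals of $\cT_\sigma$ then have values in $(0,1)$. Since $n\ge4$, the first triangle has a diagonal among its sides, so the starting segment is a diagonal. Thus $e$ is a diagonal at every step, and $x_e<\max(x_a,x_c)$. So \eqref{eq:box} applies to $C_s=B^{x'_s}$, with a single $\delta$, for all $x'$ in a neighbourhood $W$ of $x$ in $\Omega_n$. As all $x_{ij}$ are positive, we may regard $W$ as an open subset of $\RR^{n-3}$.

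In \eqref{eq:box}, take $\varphi$ to be a product of two functions. The first approximates the indicator function of $(0,1]^n$ in the edge variables. The second is a function $\psi\ge0$ of the diagonal variables with $\int\psi\prod dz_s/z_s=1$. Multiply by $\chi(x')$, where $\chi\in C_c(W)$, and integrate over $x'$. Since
\[
\int\chi(x')\,\psi\big((c_sB^{-x'_s})_s\big)\,dx'=\big(\chi(x(v))+o(1)\big)(\log B)^{3-n},
\]
we obtain $\int\chi\,d\mu=\zeta(2)\EE(f)\int\chi\,dx'$, as required.
\end{proof}

\begin{proof}[Proof of Theorem A]
Measure numbers of realizations in units of $B^n(\log B)^{n-3}$. By Lemma~\ref{lem:upperA}(c), those in which some $v_i$ is divisible by $\ell$ contribute $O(\ell^{-2})$. Those contained in a sublattice of index $\ell$ contribute $O(\ell^{1-n})$: in the sublattice all labels are divided by $\ell$, and it has $\ell+1$ overlattices of index $\ell$. Both bounds are summable. So in Proposition~\ref{prop:edges} we may exclude the second event, or both, at all primes at once. Then $\EE(f)$ becomes the product of the local probabilities.

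Every frieze is uniquely $d$ times a realization spanning $\ZZ^2$. The contribution of $d$ is $O(d^{-n})$, so we may sum the asymptotic formulas over $d$. A random $2\times n$-matrix over $\FF_\ell$ has rank $2$ with probability $(1-\ell^{-n})(1-\ell^{1-n})$. Summing $d^{-n}$ gives a factor $\zeta(n)$, and the formula for $F_n(B)$ follows.

For $S_n(B)$ we use Lemma~\ref{lem:CH}. Put $b_\ell=1-(\ell+1)^{1-n}$. The local probability is $(1-\ell^{-2})^nb_\ell$ if $\ell\nmid d$, and $(1-\ell^{-2})^n(b_\ell-s_\ell)$ if $\ell\mid d$. The sum over $d$ therefore has Euler factors
\[
(1-\ell^{-2})^n\Big(b_\ell+\frac{b_\ell-s_\ell}{\ell^n-1}\Big)=(1-\ell^{-2})^n\,\frac{b_\ell-s_\ell\ell^{-n}}{1-\ell^{-n}}.
\]
Multiplying their product by $\zeta(2)V_n$ gives the stated constant.
\end{proof}

\subsection{The configuration space}

From now on $k$ is arbitrary. We use three classical facts about a matroid of rank $k$ on $[n]$; see \cite[Chapters 40 and 42]{Schr}.
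\begin{itemize}
\item The convex hull of the vectors $e_I$ of its bases is the set of $\theta\ge0$ with $\theta([n])=k$ and $\theta(S)\le\rk S$ for all $S$.
\item Adjacent vertices of this polytope differ by some $e_i-e_j$.
\item If $k|S|\le n\rk S$ for all $S$, then there are $n$ bases covering each element exactly $k$ times. This is Edmonds' partition theorem, applied with $k$ parallel copies of each element.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:X}]
(a) By \eqref{eq:theta}, an unstable matrix has a nonempty set $S$ of columns of rank at most $j$, where $j<k$ and $k|S|\ge jn$. Then $|S|>j$, and this rank condition has codimension $(|S|-j)(k-j)$. Codimension $1$ would force $j=k-1$ and $|S|=k$, hence $(k-1)(n-k-1)\le1$. This only happens for $(k,n)=(2,4)$.

(b) Let $\mathcal R=\bigoplus_{m\in M}\mathcal R_m$ be the coordinate ring of $G$. A point $p$ is stable exactly when $\theta$ lies in the convex hull of the $e_I$ with $p_I\ne0$. Equivalently, some monomial whose weight is a positive multiple of $\theta$ does not vanish at $p$. So $U$ is the semistable locus for $\theta$. Its quotient is $\operatorname{Proj}\bigoplus_j\mathcal R_{j\theta}$, which is projective because $\mathcal R_0=\ZZ$.

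By the choice of $\theta$, this convex hull has dimension $n-1$ and contains $\theta$ in its interior. Its edge vectors $e_i-e_j$ therefore generate the lattice of integer vectors with sum $0$, and its vertices generate $M$. Moreover, the monomial above can be chosen to involve every $p_I$ that is nonzero at $p$. Inverting it gives a ring with a homogeneous unit of each degree in $M$. So $\pi$ is locally a trivial torsor, and $X$ is smooth because $U$ is.

(c) The ring $\mathcal R\otimes\overline\QQ$ is factorial and its units are constant. By (a), the complement of $U$ in $G$ has codimension at least $2$. Hence the Picard group is $M$, and $\mathcal R_m\otimes\overline\QQ$ is the space of sections of the class $m$. Dividing $\omega$ by the invariant volume form of $T$ identifies anticanonical sections with functions of weight $\kappa$, already over $\ZZ$.

(d) By \eqref{eq:theta}, a stable matrix satisfies $k|S|\le n\rk S$ for all $S$. Apply the third fact.
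\end{proof}

\subsection{Counting in boxes}

For positive reals $t_1,\dots,t_n$ write $t_I=\prod_{i\in I}t_i$ and $p/t=(p_I/t_I)_I$. The following bound holds for boxes of every shape.

\begin{Lemma}\label{lem:upperB}
Let $n\ge k$, $0<t_1\le\dots\le t_n$ and $0<\varepsilon\le1$. The number of $\SL_k(\ZZ)$-orbits of integer $k\times n$-matrices with $0<|p_I|\le t_I$ for all $I$ and $|p_{[k]}|\le\varepsilon t_{[k]}$ is
\[
O\big(\varepsilon^{1/2}(t_1\cdots t_n)^k\big).
\]
\end{Lemma}

\begin{proof}
For $n=k$ use Lemma~\ref{lem:base}. Let $n>k$. Choose $I\subseteq[n-1]$ maximizing $\rho=|p_I|/t_I$, and let $m\ge0$ satisfy $2^{-m-1}<\rho\le2^{-m}$. Apply the induction hypothesis with $2^{-m/k}t_i$ in place of $t_i$ and $\min(1,2^m\varepsilon)$ in place of $\varepsilon$. For given $m$, the first $n-1$ columns lie in
\[
O\big(2^{m/2}\varepsilon^{1/2}\,2^{-m(n-1)}(t_1\cdots t_{n-1})^k\big)
\]
orbits. The last column lies in the parallelepiped
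\[
\{z:\ |\det(v_{I\setminus\{i\}},z)|\le t_{I\setminus\{i\}}\,t_n\ \text{ for all }i\in I\},
\]
whose volume is $2^k\rho^{1-k}t_n^k$. Since $t_n$ is the largest of the $t_i$, it contains the independent vectors $v_i$, $i\in I$. By (L1), there are $O(2^{m(k-1)}t_n^k)$ choices for $v_n$. Finally, $\sum_m2^{m(1/2-(n-k))}$ converges.
\end{proof}

Write $\mathcal U=U(\ZZ)\cap U^\circ(\QQ)$. This is the set of $\SL_k(\ZZ)$-orbits of integer matrices that have no vanishing maximal minor and are stable modulo every prime.

\begin{Proposition}\label{prop:box}
Let $u\in\RR^n$ have pairwise distinct coordinates and satisfy $u_I>0$ for all $I$. Put $t_i=e^{Lu_i}$. For $\varphi\in C_c(U(\RR))$ and a function $g$ on $X(\ZZ/q)$,
\[
\lim_{L\to\infty}(t_1\cdots t_n)^{-k}\sum_{p\in\mathcal U}g(\pi p)\,\varphi(p/t)=\int g\,d\tau_{\rm fin}\cdot\int\varphi\,|\omega|.
\]
\end{Proposition}

\begin{proof}
Renumber the columns so that $u_1<\dots<u_n$, and put $Y=t_{[k]}$. For some $\delta>0$ we have
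\begin{equation}\label{eq:gaps}
Y\ge e^{\delta L},\qquad t_j/t_i\ge e^{\delta L}\quad(i\le k<j).
\end{equation}
By Lemma~\ref{lem:upperB}, the points with $|p_{[k]}|\le\varepsilon Y$ contribute $O(\varepsilon^{1/2})$ to the left side. So we may assume that $p_{[k]}\ne0$ on the support of $\varphi$. Then $\varphi$ is a compactly supported function of $z=\Delta/Y\ne0$ and $\eta_{ij}=y_{ij}t_i/(Yt_j)$.

\emph{Step 1: finitely many primes.} We claim that, for a weight $f$, summing over all orbits of integer matrices gives
\begin{equation}\label{eq:allorbits}
\sum_vf(v)\,\varphi(p(v)/t)=\Big(Z_k\,\EE(f)\int\varphi\,|\omega|+o(1)\Big)(t_1\cdots t_n)^k.
\end{equation}
Fix a representative $A=(v_1,\dots,v_k)$ for the first $k$ columns. For $j>k$, the linear map $v_j\mapsto(\eta_{ij})_i$ has determinant $\pm z^{k-1}t_j^{-k}$. It sends $v_i$ to $\pm zt_i/t_j$ times the $i$-th unit vector, which is $o(1)$ by \eqref{eq:gaps}. By (L2), applied to each residue class, the sum over $v_{k+1},\dots,v_n$ is
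\[
\Big(\bar f(A)\,|z|^{(1-k)(n-k)}\int\varphi(z,\eta)\,d\eta+o(1)\Big)\prod_{j>k}t_j^k,
\]
where $\bar f$ is the average of $f$ over these columns. Sum over $A$ with Lemma~\ref{lem:base} and compare with \eqref{eq:omega}. This proves \eqref{eq:allorbits}.

The hypersurfaces $p_I=0$ have measure zero. Applying \eqref{eq:allorbits} to functions supported near them shows that matrices with a vanishing minor are negligible.

\emph{Step 2: large primes.} Consider the orbits with $\varphi(p/t)\ne0$ that are unstable modulo some $\ell>Q$. We show that their number, divided by $(t_1\cdots t_n)^k$, tends to $0$ if first $L\to\infty$ and then $Q\to\infty$.

Take $A$ in Hermite normal form. It is upper triangular with diagonal entries $d_1,\dots,d_{k-1}>0$ and $d_k\ne0$, and the entries above $d_j$ lie in $[0,|d_j|)$. Given $d_1,\dots,d_{k-1}$, there are $\prod_{j<k}d_j^{j-1}$ choices for the first $k-1$ columns. There are $O((Y/d_1\cdots d_{k-1})^k)$ choices for $v_k$. For $j>k$ we have
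\begin{equation}\label{eq:nested}
v_j=\sum_{i\le k}\beta_iv_i\qquad\text{with }|\beta_i|\ll t_j/t_i,
\end{equation}
which leaves $O(t_j^k)$ choices by (L1). So these diagonal entries contribute $O(\prod_{j<k}d_j^{j-1-k})$ to the normalized count. This is summable, and therefore it suffices to treat fixed columns $v_1,\dots,v_{k-1}$.

The unstable matrices with these first columns form a closed subscheme $Z$ of the affine space of the remaining entries. Over $\QQ$, the group $\SL_k$ preserves stability and is transitive on independent $(k-1)$-tuples. So $Z_\QQ$ has codimension at least $2$ by Proposition~\ref{prop:X}(a).

List the remaining entries column by column, each column from bottom to top. The entries of $v_k$ lie in intervals of length $O(Y)$. As $A$ is triangular, \eqref{eq:nested} confines the $i$-th entry of $v_j$, given the earlier entries, to an interval of length $O(t_j/t_i)$ for $i<k$ and $O(Yt_j/t_k)$ for $i=k$. The product of all these lengths is $O((t_1\cdots t_n)^k)$. Each length may be taken to be at least $e^{\delta L}$ by \eqref{eq:gaps}, and all entries are at most $e^{O(L)}$. Lemma~\ref{lem:sieve} now gives the assertion.

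\emph{Step 3: the constant.} Let $Q\ge q$. Define $f_Q(v)=g(\pi p(v))$ if $v$ is stable modulo all $\ell\le Q$, and $f_Q(v)=0$ otherwise. This is a weight, because $\GL_k$ multiplies $p(v)$ by a scalar, and scalars act through $T$. Above each point of $X(\ZZ/\ell^m)$ there are $|\SL_k(\ZZ/\ell^m)|\cdot|T(\ZZ/\ell^m)|$ matrices. Their proportion among all matrices is
\[
(1-\ell^{-2})\cdots(1-\ell^{-k})\cdot(1-1/\ell)^n\,\ell^{-m\dim X}.
\]
Hence $Z_k\EE(f_Q)\to\int g\,d\tau_{\rm fin}$ as $Q\to\infty$. The infinite product converges absolutely by Proposition~\ref{prop:X}(a), and its factors are positive since $X(\ZZ)\ne\emptyset$. Steps 1 and 2 complete the proof.
\end{proof}

\subsection{Bounded height}

\begin{proof}[Proof of Theorem~\ref{thm:manin}]
By linearity and uniform approximation we may take $g=g_\infty g_{\rm fin}$, where $g_\infty\ge0$ is continuous on $X(\RR)$ and $g_{\rm fin}\ge0$ is a function on some $X(\ZZ/q)$. The case $g=1$ controls the approximation error.

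The space $U(\RR)$ is a principal $\RR^n$-bundle over a finite cover of the compact manifold $X(\RR)$. Such a bundle is trivial, so there is a proper continuous map $\lambda:U(\RR)\to\RR^n$ with $\lambda(x\cdot p)=x+\lambda(p)$. The function $\log H_\infty-h\circ\lambda$ is invariant under $\RR^n$. After adding a multiple of it to each coordinate of $\lambda$, we may assume $h\circ\lambda=\log H_\infty$.

Let $r>0$, and let $\psi\in C_c(\RR^n)$ be nonnegative with integral $1$ and support in $\{|h|\le r\}$. Put $\varphi(p)=\psi(\lambda(p))g_\infty(\pi p)$ and
\[
\Sigma(x)=\sum_{p\in\mathcal U}g_{\rm fin}(\pi p)\,\varphi((-x)\cdot p),\qquad J(L)=\int_{h(x)\le L}\Sigma(x)\,dx.
\]
Let $N(B)$ be the sum in the theorem. Each rational point has $2^n$ lifts, so
\begin{equation}\label{eq:sandwich}
J(\log B-r)\le2^nN(B)\le J(\log B+r).
\end{equation}

The function $\varphi$ has compact support. By Lemma~\ref{lem:upperB}, applied after sorting the coordinates of $x$, the function $e^{-h(x)}\Sigma(x)$ is bounded. Since all $|p_I|\ge1$, it vanishes unless $x_I\ge-C$ for all $I$, where $C$ is a constant.

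The vector $\kappa$ is interior to the cone spanned by the $e_I$. Hence the region $h\le1$ contributes $O(1)$ to $J(L)$. In the remaining region write $x=(L-s)u$ with $h(u)=1$ and $0\le s\le L-1$; then $u$ stays in a fixed compact set. Normalize $du$ by $dx=h^{n-1}dh\,du$. We get
\[
\frac{J(L)}{e^LL^{n-1}}=\int_0^{L-1}\!\!\int e^{-s}\Big(1-\frac sL\Big)^{n-1}\,e^{-(L-s)}\,\Sigma\big((L-s)u\big)\,du\,ds+o(1).
\]
For $u\notin\mathcal C$, the integrand vanishes for large $L$. For almost all $u\in\mathcal C$, Proposition~\ref{prop:box} gives its limit. By \eqref{eq:alpha}, the section $\mathcal C\cap\{h=1\}$ has volume $\alpha/k$. Dominated convergence yields
\[
\lim_{L\to\infty}\frac{J(L)}{e^LL^{n-1}}=\frac\alpha k\int g_{\rm fin}\,d\tau_{\rm fin}\cdot\int\varphi\,|\omega|.
\]
By the description of $\tau_\infty$ in Section~\ref{sec:results},
\[
\int\varphi\,|\omega|=2^nk\int\psi(x)e^{h(x)}dx\cdot\int g_\infty\,d\tau_\infty.
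\]
The integral of $\psi e^h$ lies between $e^{-r}$ and $e^r$. Insert this into \eqref{eq:sandwich} and let $r\to0$.
\end{proof}

\begin{proof}[Proof of the Corollary]
Let $X^+\subset X^\circ(\RR)$ be the image of the points with all $p_I>0$. It is nonempty and open, and its boundary has measure zero. The $e_I$ generate $M$, so the rescaling classes of friezes with coefficients are the rational points of $X^+$.

Such a point has a positive lift to $U(\ZZ)$. By stability, the columns of the corresponding matrix span $\ZZ^k$ and are nonzero modulo every prime. So the lift is a subpolygon of an $\SL_k$-frieze, by Lemma~\ref{lem:CH} for $k=2$ and by \cite{Cun} in general. Now apply Theorem~\ref{thm:manin} to approximations of the indicator function of $X^+$.

For $k=2$, the set $X^+$ is one of the $(n-1)!/2$ components of $X^\circ(\RR)$. Renumbering the points permutes these components transitively and preserves $H$.
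\end{proof}

\section{A worked example}\label{sec:example}

For a square, $\Omega_4$ is the segment $x_{13}+x_{24}=2$ with $x_{13},x_{24}\ge0$. So $V_4=2$, and Theorem~A says that $ac+bd$ has about $2\frac{\zeta(2)}{\zeta(3)}\log B$ divisors on average over $a,b,c,d\le B$. We have $s_2=4/9$, $s_3=3/32$ and $s_\ell=0$ for $\ell\ge5$. The proportion of squares that occur in Conway-Coxeter friezes therefore tends to
\[
\frac{\zeta(3)\zeta(4)}{\zeta(2)^4}\Big(1-\frac1{27}-\frac1{36}\Big)\Big(1-\frac1{64}-\frac1{864}\Big)\prod_{\ell\ge5}\Big(1-\frac1{(\ell+1)^3}\Big)\approx0.16.
\]

For a pentagon, write the values on the five diagonals as $1+y_i$ with $i\in\ZZ/5$, numbered so that $y_{i-1}+y_{i+1}=\max(y_i,0)$. In the coordinates $(y_1,y_2)$, the conditions $y_i\ge-1$ describe the square $[-1,1]^2$ together with two triangles. One has vertices $(1,0),(2,1),(1,1)$, and the other is its mirror image in the line $y_1=y_2$. Thus $V_5=5$ and
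\[
F_5(B)\sim\frac{75}{\pi^2}\,B^5(\log B)^2.
\]

We turn to Theorem~B for $k=2$ and odd $n$. A configuration is stable when fewer than $n/2$ of its points coincide at any one place. Counting such configurations over $\FF_\ell$ and dividing by $|\PGL_2(\FF_\ell)|$ gives
\[
|X_{2,n}(\FF_\ell)|=\frac1{\ell(\ell-1)}\Big((\ell+1)^{n-1}-\sum_{j>n/2}\binom nj\ell^{n-j}\Big).
\]
For $n=5$ this is $\ell^2+5\ell+1$, and \eqref{eq:alpha} gives $\alpha=1/144$. These are the known values for the quintic del Pezzo surface. For heptagons, $X_{2,7}$ is a Fano fourfold, and the number of its points in general position of height at most $B$ is asymptotic to
\[
\frac{\tau_\infty(X_{2,7}(\RR))}{19200}\prod_\ell\Big(1-\frac1\ell\Big)^7\Big(1+\frac7\ell+\frac{22}{\ell^2}+\frac7{\ell^3}+\frac1{\ell^4}\Big)\,B(\log B)^6.
\]
One in $360$ of these points is the class of a heptagon in a Conway-Coxeter frieze.

\end{document}
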